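\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Hd}{\dot H^1}
\newcommand{\Hm}{\dot H^{-1}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\title{Existence of potentials with prescribed fixed angle scattering data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an existence theorem for the fixed angle inverse scattering problem in three dimensions, with one incident direction and data of any size. Every function $a(\omega,k)$ with $\iint(1+k^2)|a|^2\,d\omega\,dk<\infty$ is the scattering amplitude of a real square integrable potential without bound states. The same is true after adding to $a$ the Born data of any real Schwartz function. This describes exactly the range of the scattering map on a class containing all smooth compactly supported potentials with no bound states and no zero resonance. The proof combines a fixed point argument with two nonlinear Plancherel identities. As applications, we remove bound states without changing the data and obtain an approximation scheme that needs no smallness condition.
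\end{abstract}

\section{Introduction and statement of results}

Let $q$ be a real, bounded and compactly supported function on $\R^3$. For $k>0$ and $\omega\in S^2$, exactly one solution of $(-\Delta+q-k^2)u=0$ differs from the plane wave $e^{ik\omega\cdot x}$ by an outgoing wave. It solves the Lippmann--Schwinger equation
\begin{equation}\label{LS}
u(x,\omega,k)=e^{ik\omega\cdot x}-\int_{\R^3}\frac{e^{ik|x-x'|}}{4\pi|x-x'|}\,q(x')u(x',\omega,k)\,dx'.
\end{equation}
We fix the incident direction $\theta=(0,0,1)$ and write $x=(y,z)\in\R^2\times\R$. The \emph{fixed angle scattering amplitude} of $q$ is
\begin{equation}\label{amp}
u_\infty(\omega,k)=\int_{\R^3}e^{-ik\omega\cdot x}q(x)u(x,\theta,k)\,dx,\qquad \omega\in S^2,\ k>0 .
\end{equation}
Both $q$ and $u_\infty$ depend on three variables, so one may hope to prescribe $u_\infty$ freely. This is the existence problem that we study: given a function $a(\omega,k)$, is there a potential whose amplitude is $a$?

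In dimension one the corresponding problem has a complete answer (see Deift and Trubowitz \cite{DT}). For the one dimensional Helmholtz equation, Sylvester, Winebrenner and Gylys-Colwell \cite{SWG} found a nonlinear Plancherel identity and characterized the reflection coefficients. In higher dimensions the full scattering amplitude is overdetermined and must satisfy nonlinear compatibility conditions (see Faddeev \cite{F}, and Henkin and Novikov \cite{HN}).

Moses \cite{Mo} and Prosser \cite{Pr} avoided these conditions by keeping only three of the variables. They built a potential as a power series in the data, which requires the data to be small. For backscattering, Eskin and Ralston \cite{ER} showed that the scattering map is a local diffeomorphism near generic potentials (see also Melrose and Uhlmann \cite{MU}). For a single wave number, Ramm \cite{Ra} studied the approximation of a given function on the sphere by fixed angle amplitudes.

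Most other work on fixed angle data assumes that they come from a potential. Bayliss, Li and Morawetz \cite{BLM} proved uniqueness for vanishing data, and Stefanov \cite{St} for small and for generic potentials. Rakesh and Salo \cite{RS1,RS2} proved that two opposite incident directions determine any smooth compactly supported potential. Barcel\'o, Castro, Luque and Vilela \cite{BCLV} wrote the reconstruction as a fixed point problem and proved that their iteration converges for small potentials.

Our purpose is to solve such a fixed point problem with no smallness condition, and without assuming that the data come from a potential. We know of no earlier result of this kind for formally determined scattering data in dimension greater than one, apart from cases that symmetry reduces to dimension one.

We first describe the data. Let $\D$ be the space of complex square integrable functions on $S^2\times(0,\infty)$, regarded as a real Hilbert space with
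$$
(a,\beta)=\frac1{(2\pi)^3}\re\int_0^\infty\!\!\int_{S^2}a\,\overline\beta\,d\omega\,dk,\qquad \|a\|^2=(a,a),
$$
and let $\D_1=\{a\in\D:ka\in\D\}$. The linearization of \eqref{amp} at $q=0$ is the Born operator
$$
Bf(\omega,k)=\widehat f\big(k(\omega-\theta)\big),\qquad \widehat f(\xi)=\int e^{-i\xi\cdot x}f(x)\,dx .
$$
The points $\xi=k(\omega-\theta)$ fill a half space, and $2|\xi|^{-2}d\xi=d\omega\,dk$. Hence $B$ is unitary from the real Sobolev space $\Hm(\R^3)$ onto $\D$. The function $q_\theta=B^{-1}u_\infty$ is the (real) \emph{Born approximation} of $q$.

Next we describe the potentials. Let $\Hd$ be the space of real $f\in L^6(\R^3)$ with $\nabla f\in L^2$, and put
$$
X=\{h\in\Hd:\nabla h\in H^1\},\qquad \|h\|_X=\|\nabla h\|_{H^1}.
$$
To each $h\in X$ we associate
\begin{equation}\label{miura}
q_h=\Delta h+|\nabla h|^2=e^{-h}\Delta e^h\in L^2(\R^3).
\end{equation}
This is the usual ground state, or Miura, parametrization (see \cite{KPST} for the line). The operator $-\Delta+q_h$ is nonnegative, and $q_h$ determines $h$.

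We say that $q$ has a \emph{zero resonance} if $(-\Delta+q)f=0$ for some nonzero $f\in\Hd$. Every bounded compactly supported $q$ with no negative eigenvalues and no zero resonance has the form \eqref{miura}. Indeed, its quadratic form is then coercive on $\Hd$, so $(-\Delta+q)v=0$ has a solution with $v-1\in\Hd$. Testing with the negative part of $v$ and using Harnack's inequality gives $v>0$, and we take $h=\log v$.

Our first theorem defines the amplitude of every potential \eqref{miura}, in the same way that Plancherel's theorem defines the Fourier transform on $L^2$.

\begin{theorem}\label{thA}
The map that sends $h$ to the amplitude \eqref{amp} of $q_h$, defined when $q_h$ is bounded and compactly supported, has a unique continuous extension $\Sc:X\to\D$. It satisfies
\begin{equation}\label{P0}
\|\Sc(h)\|=\|\nabla h\|_{L^2},\qquad h\in X.
\end{equation}
\end{theorem}

The main result is the following.

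\begin{theorem}\label{thB}
Let $q_0$ be a real Schwartz function on $\R^3$.
\begin{itemize}
\item[(i)] For every $a\in Bq_0+\D_1$ there exists $h\in X$ such that $\Sc(h)=a$.
\item[(ii)] For $h\in X$, we have $\Sc(h)\in Bq_0+\D_1$ if and only if
\begin{equation}\label{qg}
q_h=q_0-2\partial_zg\quad\text{for some } g\in\Hd .
\end{equation}
In that case, with $a=\Sc(h)$, the norm $\|h\|_X$ is bounded in terms of $q_0$, $\|a\|$ and $\|k(a-Bq_0)\|$.
\item[(iii)] If \eqref{qg} holds with $q_0=0$, then
\begin{equation}\label{P1}
\|k\,\Sc(h)\|=\|\nabla g\|_{L^2},\qquad\text{and hence}\qquad \|q_h\|_{L^2}\le2\|k\,\Sc(h)\|.
\end{equation}
\end{itemize}
\end{theorem}

\begin{remark}
Thus $\Sc$ maps the class defined by \eqref{qg} onto the whole affine space $Bq_0+\D_1$. The data need not be small and satisfy no compatibility condition. In particular, every real Schwartz function is the Born approximation of a potential. The role of $q_0$ is to account for the line integrals of the potential in the direction $\theta$, which produce a forward peak in the amplitude at high energy.
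\end{remark}

\begin{remark}
The solution cannot be required to have compact support, because \eqref{amp} is then real analytic. We do not prove that the solution is unique in $X$. The dimension matters too. Square integrable potentials in $\R^d$ are locally subcritical when $2>d/2$, and they are covered by Lemma \ref{lemIS} when $2\le(d+1)/2$. Both conditions hold only for $d=3$.
\end{remark}

\begin{remark}
For smooth compactly supported potentials, \eqref{P0} and \eqref{P1} are sum rules which can also be derived from the optical theorem and the forward dispersion relation of Khuri \cite{Kh}. What is new is their extension to a class in which the inverse problem can be solved, and their use to solve it.
\end{remark}

The proof works in the time domain, as do \cite{BLM,RS1}. Given $a$ and a trial function $h$, we take the solution $\varphi$ of $\varphi_{tt}-\Delta\varphi+q_h\varphi=0$ that radiates $a$ as $t\to+\infty$. We follow it backwards to the characteristic plane $t=z$ and call its trace $T_ha$. If $T_ha=1-e^h$, then $(e^h+\varphi)\one_{t>z}$ is a solution with a unit jump across $t=z$. It is therefore the response to a plane step wave, and $a$ is its amplitude. Conservation of energy makes $T_h$ an isometry however large $h$ is. This takes the place of the estimates for the Born series used in \cite{BCLV}.

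\paragraph{Notation.}
We write $\|\cdot\|_p$ for the norm of $L^p(\R^3)$, $\langle\cdot,\cdot\rangle$ for the duality between $\Hm$ and $\Hd$, $\Box=\partial_t^2-\Delta$, and $\D_c=C_c^\infty(S^2\times(0,\infty))$. We set
$$
\|h\|_Y=\|\nabla h\|_2+\|\nabla h\|_4,\qquad [q_0]=\max_{|\alpha|\le2}\,\sup_x\,(1+|x|)^4|\partial^\alpha q_0(x)| .
$$
Functions in $X$ are H\"older continuous, tend to zero at infinity, and satisfy
\begin{equation}\label{GN}
\|h\|_\infty\le C\|h\|_Y,\qquad \|\nabla h\|_4\le C\|\nabla h\|_2^{1/4}\|\nabla^2h\|_2^{3/4}.
\end{equation}
For $h\in X$ we put
$$
b=\nabla h,\qquad D_hf=\nabla f-bf=e^h\nabla(e^{-h}f),\qquad L_h=-\Delta+q_h=D_h^*D_h .
$$
Since $b\in L^3$, multiplication by $e^{\pm h}$ is bounded on $\Hd$. Hence $\|D_hf\|_2$ is an equivalent norm on $\Hd$, with constants that depend only on $\|h\|_Y$, and $L_h:\Hd\to\Hm$ is an isomorphism. Constants written $C(\cdot)$ are nondecreasing in their arguments.

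Section 2 contains the proofs of the two theorems, and Section 3 gives three applications.

\section{Proofs}

Both theorems rest on two propositions about the linear operator $T_h$. In the first subsection we state them and deduce the theorems. In the second we construct $T_h$ and prove the propositions.

\subsection{Proof of Theorems \ref{thA} and \ref{thB}}

\begin{proposition}\label{propT}
For each $h\in X$ there is a real linear bijection $T_h:\D\to\Hd$ with the following properties.
\begin{itemize}
\item[(i)] $\|D_hT_ha\|_2=\|a\|$ for all $a\in\D$.
\item[(ii)] If $h_j\to h$ weakly in $X$ and $a\in\D$, then $D_{h_j}T_{h_j}a\to D_hT_ha$ strongly in $L^2$.
\item[(iii)] If $q_h$ is bounded and compactly supported, then its amplitude belongs to $\D$ and $T_hu_\infty=1-e^h$.
\end{itemize}
\end{proposition}

The second key point relates the decay of $a$ in $k$ to the regularity of $T_ha$. It is essential that the bound involves $h$ only through $\|\nabla h\|_2$.

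\begin{proposition}\label{propR}
Let $h\in X$ and $a\in\D$, and let $q_0$ be a real Schwartz function. Then $a-Bq_0\in\D_1$ if and only if $L_hT_ha=q_0-2\partial_zg$ for some $g\in\Hd$. This $g$ is unique, and
\begin{equation}\label{Dg}
\Big|\,\|D_hg\|_2-\|k(a-Bq_0)\|\,\Big|\le C_1[q_0]\big(1+\|\nabla h\|_2\big),
\end{equation}
where $C_1$ is an absolute constant.
\end{proposition}

We also need two elliptic lemmas.

\begin{lemma}\label{lemE}
Let $h\in X$, and let $m\in\Hd$ satisfy $L_hm\in L^2$. Then $W=e^{-h}m$ belongs to $X$, and
$$
\|W\|_X+\|D_hm\|_{H^1}\le C(\|h\|_Y)\big(\|D_hm\|_2+\|L_hm\|_2\big).
$$
\end{lemma}

\begin{proof}
We have $\Delta W=-2b\cdot\nabla W-e^{-h}L_hm$, which lies in $L^{3/2}+L^2$ because $b\in L^6$. Therefore $\nabla W=(1-\Delta)^{-1}(\nabla W-\nabla\Delta W)\in L^3$. It follows that $\Delta W\in L^2$, so $W\in X$. By \eqref{GN},
$$
\|\nabla^2W\|_2\le C\|b\|_4\|\nabla W\|_2^{1/4}\|\nabla^2W\|_2^{3/4}+\|e^{-h}L_hm\|_2 ,
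$$
and Young's inequality bounds $\|W\|_X$. Finally, $D_hm=e^h\nabla W$ has gradient $e^h(\nabla^2W+b\otimes\nabla W)$, and $\|b\otimes\nabla W\|_2\le\|b\|_4\|\nabla W\|_4$.
\end{proof}

The next lemma contains the cancellation that allows large data.

\begin{lemma}\label{lemA}
Suppose that $h\in X$ satisfies \eqref{qg}. Then
\begin{equation}\label{cubic}
\|D_hg\|_2^2=\|\nabla g\|_2^2+\int q_0\,g^2\,dx .
\end{equation}
Moreover, $\|h\|_X\le C(A)$, where $A=[q_0]+\|\nabla h\|_2+\|D_hg\|_2$.
\end{lemma}

\begin{proof}
Expanding the square gives
$$
\|D_hg\|_2^2=\|\nabla g\|_2^2+\int\big(|b|^2g^2-b\cdot\nabla(g^2)\big)\,dx .
$$
Let $\chi\in C_c^\infty(\R^3)$ be real, even and equal to $1$ near $0$. Let $\Pi_N$ be the Fourier multiplier $\chi(\xi/N)-\chi(N\xi)$, which tends strongly to the identity on $L^p$ for $1<p<\infty$. The function $g_N=\Pi_Ng$ lies in every $H^s$, so $\int g_N^2\,\partial_zg_N=0$. Apply $\Pi_N$ to the equation $\dv b+|b|^2=q_0-2\partial_zg$ and integrate against $g_N^2$:
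$$
\int\big(\Pi_N(|b|^2)\,g_N^2-\Pi_Nb\cdot\nabla(g_N^2)\big)\,dx=\int(\Pi_Nq_0)\,g_N^2\,dx .
$$
Since $b\in L^3$, $q_0\in L^{3/2}$ and $g_N\to g$ in $\Hd$, we may let $N\to\infty$. This proves \eqref{cubic}.

The last term in \eqref{cubic} may be negative. To control it, observe that $|\nabla\log(1+|g|)|\le|D_hg|+|b|$. By the Sobolev and Chebyshev inequalities, the set where $|g|>\lambda$ has measure at most $CA^6(\log(1+\lambda))^{-6}$. H\"older's inequality then gives
$$
\int|q_0|\,g^2\,dx\le\lambda^2\|q_0\|_1+C\|q_0\|_\infty\frac{A^4}{(\log(1+\lambda))^4}\,\|\nabla g\|_2^2 .
$$
We choose $\lambda=\lambda(A)$ so that the coefficient of $\|\nabla g\|_2^2$ is at most $1/2$. Then \eqref{cubic} yields $\|\nabla g\|_2\le C(A)$, and so $\|q_h\|_2\le C(A)$.

The positive function $e^h$ solves $\Delta e^h=q_he^h$. Since $2>3/2$, Harnack's inequality holds on unit balls with a constant that depends only on $\|q_h\|_2$ (see \cite{Se}). Thus the oscillation of $h$ on every unit ball is at most $C(A)$. As $\|h\|_6\le CA$, we get $\|h\|_\infty\le C(A)$. Consequently $\nabla e^h$ and $\Delta e^h$ are bounded in $L^2$ by $C(A)$. By \eqref{GN}, $\nabla h=e^{-h}\nabla e^h$ is bounded in $L^4$. Hence $\Delta h=q_h-|\nabla h|^2$ is bounded in $L^2$.
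\end{proof}

\emph{Proof of Theorem \ref{thA}.}
For $h\in X$ we have $1-e^h\in\Hd$, and we define
$$
\Sc(h)=T_h^{-1}(1-e^h).
$$
By Proposition \ref{propT}(iii), this extends the amplitude \eqref{amp}. Since $D_h(1-e^h)=-\nabla h$, Proposition \ref{propT}(i) gives
\begin{equation}\label{misfit}
\|\Sc(h)-a\|=\|\nabla h+D_hT_ha\|_2,\qquad a\in\D .
\end{equation}
The choice $a=0$ is \eqref{P0}. If $h_j\to h$ in $X$, we apply \eqref{misfit} to $h_j$ with $a=\Sc(h)$. By Proposition \ref{propT}(ii), the right hand side tends to zero, so $\Sc$ is continuous. The extension is unique because $C_c^\infty(\R^3)$ is dense in $X$.
\hfill$\Box$

\medskip
\emph{Proof of Theorem \ref{thB}.}
We argue in three steps. The first proves (ii) and (iii), the second introduces the fixed point map, and the third proves (i).

\underline{STEP 1}.
Let $h\in X$ and $a=\Sc(h)$. Then $L_hT_ha=L_h(1-e^h)=q_h$, so the equivalence in (ii) is given by Proposition \ref{propR}. By \eqref{P0} and \eqref{Dg},
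$$
\|\nabla h\|_2=\|a\|,\qquad \|D_hg\|_2\le\|k(a-Bq_0)\|+C_1[q_0](1+\|a\|).
$$
Lemma \ref{lemA} now shows that
\begin{equation}\label{apriori}
\|h\|_X\le C\big([q_0],\|a\|,\|k(a-Bq_0)\|\big).
\end{equation}
If $q_0=0$, then \eqref{Dg} and \eqref{cubic} give $\|ka\|=\|D_hg\|_2=\|\nabla g\|_2$, which is (iii).

\underline{STEP 2}.
Fix $a\in Bq_0+\D_1$. Let $\mathbb P=\nabla\Delta^{-1}\dv$ be the orthogonal projection of $L^2(\R^3;\R^3)$ onto $\nabla\Hd$. For $h\in X$, define $\Phi(h)\in\Hd$ by
\begin{equation}\label{Phi}
\nabla\Phi(h)=-\mathbb P\,D_hT_ha .
\end{equation}
By Proposition \ref{propR}, $\|L_hT_ha\|_2\le C(\|h\|_Y)$; here the constants also depend on $a$ and $q_0$. Since $\mathbb P$ is bounded on $H^1$, Lemma \ref{lemE} gives
\begin{equation}\label{PhiX}
\|\Phi(h)\|_X\le C(\|h\|_Y).
\end{equation}
Suppose that $h_j\to h$ weakly in $X$. Then $\Phi(h_j)\to\Phi(h)$ in $\Hd$ by Proposition \ref{propT}(ii). By \eqref{PhiX} and \eqref{GN}, also
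\begin{equation}\label{PhiY}
\|\Phi(h_j)-\Phi(h)\|_Y\to0 .
\end{equation}

We claim that, for $h\in X$ and $0\le s\le1$,
\begin{equation}\label{fixed}
h=s\,\Phi(h)\quad\Longrightarrow\quad\Sc(h)=sa .
\end{equation}
Put $f=e^{-h}(sT_ha-1+e^h)\in\Hd$, so that $e^h\nabla f=sD_hT_ha+\nabla h$. If $h=s\Phi(h)$, then \eqref{Phi} says that $\mathbb P(e^h\nabla f)=0$. Taking the scalar product with $\nabla f$ gives $\int e^h|\nabla f|^2=0$. Hence $f=0$, which proves the claim.

\underline{STEP 3}.
We use the retraction argument of Schaefer \cite{Sch}. Applying \eqref{apriori} to $sa$ and $sq_0$, we find $M>0$ such that
\begin{equation}\label{M}
h\in X,\quad 0\le s\le1,\quad\Sc(h)=sa\quad\Longrightarrow\quad\|h\|_Y<M .
\end{equation}
Let $N$ be the constant $C(M)$ in \eqref{PhiX}, and set
$$
\mathcal K=\{h\in X:\|h\|_Y\le M,\ \|h\|_X\le N\},\qquad
\Psi(h)=\frac{M}{\max(M,\|\Phi(h)\|_Y)}\,\Phi(h).
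$$
The set $\mathcal K$ is convex, and it is compact and metrizable in the weak topology of $X$. The map $\Psi$ sends $\mathcal K$ into itself, and it is weakly continuous by \eqref{PhiY}. The Schauder--Tychonoff theorem gives $h\in\mathcal K$ with $h=\Psi(h)$.

Thus $h=s\Phi(h)$ for some $0<s\le1$, and $\|h\|_Y=M$ if $s<1$. By \eqref{fixed} we have $\Sc(h)=sa$, and then \eqref{M} gives $\|h\|_Y<M$. Therefore $s=1$ and $\Sc(h)=a$.
\hfill$\Box$

\subsection{Proofs of the key points}

Fix $h\in X$ and consider the acoustic equation
\begin{equation}\label{wave}
e^{2h}w_{tt}=\dv(e^{2h}\nabla w).
\end{equation}
Equivalently, $\varphi=e^hw$ solves $\varphi_{tt}+L_h\varphi=0$. Let $\E$ be the Hilbert space of real solutions with $(w,w_t)\in C(\R;\Hd\times L^2)$. Its norm is given by the conserved energy
$$
\|w\|_\E^2=\int\big(P^2+|V|^2\big)\,dx,\qquad P=e^hw_t,\quad V=e^h\nabla w .
$$
Time translations form a strongly continuous group of isometries of $\E$. We call $w$ \emph{regular} if it lies in the domain of the generator, that is, if $w_t\in\E$. By Lemma \ref{lemE}, a regular solution belongs to $C(\R;X)$, and $P,V\in C(\R;H^1)\cap C^1(\R;L^2)$. These satisfy
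\begin{equation}\label{system}
P_t=\dv V+b\cdot V,\qquad V_t=\nabla P-bP,
\end{equation}
so that $\partial_t(P^2+|V|^2)=2\dv(PV)$.

Let $\ell(x)$ be smooth with $|\nabla\ell|\le1$, and let $e(t)$ be the integral of $P^2+|V|^2$ over $\{\ell(x)<t\}$ at time $t$. For regular $w$ and $t_1<t_2$, the divergence theorem gives the flux identity
\begin{equation}\label{flux}
\int_{t_1\le\ell(x)<t_2}\Big(|V+P\nabla\ell|^2+(1-|\nabla\ell|^2)P^2\Big)\Big|_{t=\ell(x)}dx=e(t_2)-e(t_1)\le\|w\|_\E^2 .
\end{equation}

We parametrize the free waves by
$$
w^0_\beta(x,t)=\frac1{(2\pi)^3}\re\int_0^\infty\!\!\int_{S^2}e^{ik(\omega\cdot x-t)}\beta(\omega,k)\,d\omega\,dk .
$$
By Plancherel's theorem, $\beta\mapsto w^0_\beta$ is unitary from $\D$ onto the finite energy solutions of $\Box w=0$. For $\beta\in\D_c$, stationary phase gives the standard estimate
\begin{equation}\label{decay}
|w^0_\beta|+|\nabla_{x,t}w^0_\beta|\le C_\beta\,t^{-1}\big(1+\big||x|-t\big|\big)^{-2},\qquad t\ge1 .
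\end{equation}

We shall use the following results of Koch and Tataru, and of Ionescu and Schlag.

\begin{lemma}\label{lemIS}{\rm(\cite{KT}; \cite[Theorem 1.3 and Proposition 1.4]{IS}.)}
Let $q\in L^2(\R^3)$ be real. Then $-\Delta+q$ has no positive eigenvalues. If $I\subset(0,\infty)$ is compact, then $(-\Delta+q-\lambda\pm i\varepsilon)^{-1}$ is bounded from $L^{4/3}$ to $L^4$, uniformly for $\lambda\in I$ and $0<\varepsilon\le1$.
\end{lemma}

Let $H$ be $L_h$ or $-\Delta$. By the lemma and Stone's formula, $H$ is absolutely continuous on $(0,\infty)$, and $\||q_h|^{1/2}\one_J(H)\|^2_{L^2\to L^2}\le C|J|$ for all intervals $J\subset I$. This bound is preserved by the change of variable $\lambda\mapsto\sqrt\lambda$. By Kato's characterization of smooth operators \cite[Theorem XIII.25]{RSi}, it implies
\begin{equation}\label{kato}
\int_\R\big\||q_h|^{1/2}e^{it\sqrt H}\one_I(H)f\big\|_2^2\,dt\le C\|f\|_2^2,\qquad H=L_h\ \text{ or }\ H=-\Delta .
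\end{equation}

\emph{Proof of Proposition \ref{propT}.}
We construct $T_h$ from a wave operator, treated in Steps 1 and 2, and a trace operator, treated in Steps 3 and 4. Steps 5 and 6 prove (ii) and (iii).

\underline{STEP 1}.
We use Cook's method. For $\beta\in\D_c$, the free wave satisfies
$$
\partial_t^2w^0_\beta-e^{-2h}\dv(e^{2h}\nabla w^0_\beta)=-2b\cdot\nabla w^0_\beta .
$$
By \eqref{decay} and the Cauchy--Schwarz inequality, for $t\ge1$,
$$
\int_t^\infty\|b\cdot\nabla w^0_\beta(s)\|_2\,ds\le Ct^{-1/2}\Big(\iint\frac{|b(x)|^2\,dx\,ds}{(1+||x|-s|)^4}\Big)^{1/2}\le Ct^{-1/2}\|b\|_2 .
$$
Duhamel's formula from $t=+\infty$ therefore gives a unique $w_\beta\in\E$ such that
\begin{equation}\label{cook}
\|\nabla_{x,t}(w_\beta-w^0_\beta)(t)\|_2\le C_\beta(\|h\|_Y)\,t^{-1/2},\qquad t\ge1 .
\end{equation}
The function $h$ tends to zero at infinity, and the energy of $w^0_\beta$ leaves every compact set. Hence $\|w_\beta\|_\E=\|\beta\|$.

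Thus $\beta\mapsto w_\beta$ extends to an isometry of $\D$ into $\E$, and the left hand side of \eqref{cook} tends to zero for every $\beta\in\D$. Multiplication of $\beta$ by $e^{-ik\tau}$ corresponds to time translation by $\tau$. So $w_\beta$ is regular when $\beta\in\D_1$, and then $\partial_tw_\beta=w_{-ik\beta}$.

\underline{STEP 2}.
We show that every $w\in\E$ equals some $w_\beta$. The operator $L_h$ is nonnegative and has trivial kernel. By density we may therefore assume that $\varphi=e^hw=\re e^{-it\sqrt{L_h}}f$, where $f=\one_I(L_h)f\in L^2$ and $I\subset(0,\infty)$ is a compact interval. Then $\varphi(t)$ and $\varphi_t(t)$ tend to zero weakly in $H^2$ as $t\to\infty$.

Choose a real $\chi\in C_c^\infty(0,\infty)$ equal to $1$ on $I$, and put $\psi=\chi(-\Delta)\varphi$. Since $q_h$ is relatively compact, $\chi(L_h)-\chi(-\Delta)$ is compact on $L^2$. It is also bounded from $L^2$ to $H^2$, and hence compact from $L^2$ to $H^1$. Multiplication by $e^{-h}-1$ is compact from $H^2$ to $H^1$. It follows that $\|\nabla_{x,t}(w-\psi)(t)\|_2\to0$.

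On the other hand, $\Box\psi=-\chi(-\Delta)(q_h\varphi)$, and $|q_h|^{1/2}\varphi\in L^2(\R^4)$ by \eqref{kato} for $L_h$. By the dual of \eqref{kato} for $-\Delta$, the integrals
$$
\int_0^\infty e^{\pm is\sqrt{-\Delta}}\,\chi(-\Delta)\big(q_h\varphi(s)\big)\,ds
$$
converge in $L^2$. By Duhamel's formula, $\psi$ is asymptotic in energy to a free wave $w^0_\beta$. The conserved energy of $w-w_\beta$ then tends to zero, so $w=w_\beta$.

\underline{STEP 3}.
For regular $w$, put $W(x,\tau)=w(x,z+\tau)$ and $m(\tau)=e^hW(\cdot,\tau)$. Then $D_hm(\tau)$ is the restriction of $V+P\theta$ to $t=z+\tau$. Let $e_\tau(t)$ be the energy in $\{z+\tau<t\}$ at time $t$. By \eqref{flux}, $e_\tau$ is nondecreasing and
\begin{equation}\label{fluxtau}
\|D_hm(\tau)\|_2^2=e_\tau(+\infty)-e_\tau(-\infty)\le\|w\|_\E^2 .
\end{equation}
Hence $W(\cdot,\tau)$ differs by a constant from a function in $L^6$. The constant is zero, because $W\to0$ as $|y|\to\infty$ with $|z|\le1$. So $m(\tau)\in\Hd$. The map $\gamma w=m(0)$ extends to a bounded operator $\gamma:\E\to\Hd$, which agrees with the usual trace of $e^hw\in H^1_{loc}(\R^4)$ on $t=z$. We define
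$$
T_h\beta=\gamma w_\beta .
$$

For regular $w$ we have $m\in C^1(\R;\Hd)$ and $m'(0)=\gamma w_t$. In the variables $(x,\tau)$, equation \eqref{wave} becomes
\begin{equation}\label{null}
L_hm(\tau)=-2\partial_zm'(\tau).
\end{equation}
In particular $\partial_zm'(\tau)\in\Hm$. Taking Fourier transforms, we see that
\begin{equation}\label{skew}
\langle\partial_zf_1,f_2\rangle=-\langle\partial_zf_2,f_1\rangle\qquad\text{if } f_1,f_2\in\Hd\ \text{ and }\ \partial_zf_1,\partial_zf_2\in\Hm .
\end{equation}
Therefore $\frac d{d\tau}\|D_hm\|_2^2=2\langle L_hm,m'\rangle=-4\langle\partial_zm',m'\rangle=0$. So the quantity \eqref{fluxtau} is independent of $\tau$.

Now take $w=w_\beta$ with $\beta\in\D_c$. For fixed $\tau$, \eqref{decay} shows that the energy of $w^0_\beta$ in $\{z+\tau\ge t\}$ is $O(1/t)$. Hence $e_\tau(+\infty)=\|\beta\|^2$. Also $e_\tau(-\infty)\le e_\tau(0)$, which tends to zero as $\tau\to+\infty$. The constant value of \eqref{fluxtau} is thus $\|\beta\|^2$, and (i) follows by density.

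\underline{STEP 4}.
By (i), the range of $T_h$ is closed. By Step 2, it equals the range of $\gamma$. To see that $T_h$ is onto, it suffices to show that every $\psi\in C_c^\infty(\R^3)$ is a trace.

Suppose that $\psi$ is supported in $|z|<R$. Let $v$ solve $v_{tt}+L_hv=-(L_h\psi)\one_{t>z}$, with $v=0$ for $t\le-R$. Since $L_h\psi\in L^2$, we have $v\in C(\R;H^1)\cap C^1(\R;L^2)$. By finite speed of propagation, $v=0$ for $t<z$.

Let $w\in\E$ be the solution for which $e^hw$ has the same Cauchy data as $\psi+v$ at $t=R$. The difference $e^hw-\psi-v$ vanishes for $t\ge R$, and its source $-(L_h\psi)\one_{t<z}$ is supported in $t\le z$. By finite speed of propagation backwards in time, it vanishes for $t>z$. Taking traces on $t=z$ gives $\gamma w=\psi$.

\underline{STEP 5}.
By (i), it is enough to prove (ii) for $a=\beta\in\D_c$. The functions $h_j$ are bounded in $X$ and converge locally uniformly to $h$. Let $w_j$ be the solution of Step 1 for $h_j$. These solutions have bounded energy and satisfy \eqref{cook} uniformly in $j$.

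Any weak limit point of $w_j$ in $H^1_{loc}(\R^4)$ is a finite energy solution of \eqref{wave} that satisfies \eqref{cook}, so it equals $w_\beta$. The traces of $w_j$ on $t=z$ therefore converge in distributions to that of $w_\beta$. Hence $D_{h_j}T_{h_j}\beta\to D_hT_h\beta$ weakly in $L^2$. By (i), all these vector fields have the same norm $\|\beta\|$, so the convergence is strong.

\underline{STEP 6}.
Let $q=q_h$ be bounded and compactly supported. For $\beta\in\D_c$, put
$$
\varphi(x,t)=\frac1{(2\pi)^3}\re\int_0^\infty\!\!\int_{S^2}\overline{u(x,-\omega,k)}\,e^{-ikt}\beta(\omega,k)\,d\omega\,dk .
$$
This solves $\varphi_{tt}+L_h\varphi=0$. Since $u$ is smooth in $k>0$, the norm $\|q\varphi(t)\|_2$ decreases rapidly as $|t|\to\infty$. By \eqref{LS},
$$
\varphi(x,t)=w^0_\beta(x,t)-\int\frac{q(x')\,\varphi(x',t+|x-x'|)}{4\pi|x-x'|}\,dx' .
$$
The integral is the advanced wave generated by a source in $L^1(\R;L^2)$, so its energy tends to zero as $t\to+\infty$. So does the energy of $(e^{-h}-1)w^0_\beta$, by \eqref{decay}. Hence $e^{-h}\varphi=w_\beta$, and $T_h\beta(x)=\varphi(x,z)$.

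The reciprocity relation states that $u_\infty(\omega,k)=\int e^{ikz}q(x)u(x,-\omega,k)\,dx$. Using it together with (i) and $L_h(1-e^h)=q$, we obtain
$$
\big(T_h^{-1}(1-e^h),\beta\big)=\langle L_h(1-e^h),T_h\beta\rangle=\int q(x)\varphi(x,z)\,dx=(u_\infty,\beta).
$$
Since $\beta\in\D_c$ is arbitrary, (iii) follows.
\hfill$\Box$

\medskip
The forward peak is handled by the next estimate. Its left hand side involves $k\beta$, but its right hand side involves only $\beta$. The gain comes from a null form, which is controlled by the energy flux through the hyperbolas $t^2-z^2=\sigma^2$. We write $T_0$ for the operator corresponding to $h=0$.

\begin{lemma}\label{lemN}
Let $h\in X$ and let $q_0$ be a real Schwartz function. For $\beta\in\D_1$, put
$$
\Lambda(\beta)=\int q_0\,(T_h-T_0)(-ik\beta)\,dx .
$$
Then $|\Lambda(\beta)|\le C_1[q_0](1+\|b\|_2)\|\beta\|$, where $C_1$ is an absolute constant.
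\end{lemma}

\begin{proof}
By density we may assume that $\beta\in\D_c$. The problem is invariant under the space-time translations that preserve the plane $t=z$. By a partition of unity, it therefore suffices to treat $q_0$ supported in the unit ball with $\|q_0\|_{C^2}\le1$. All constants in this proof are absolute.

\underline{STEP 1}.
We build an approximate solution of $\Box U=-q_0\,\delta(t-z)$. Put
$$
g_0(y,z)=-\frac12\int_{-\infty}^zq_0(y,s)\,ds,\qquad G(y)=g_0(y,1),\qquad
\mu(y,\sigma)=\frac1{2\pi}\int_{S^1}G(y+\sigma\nu)\,d\nu .
$$
The circular mean $\mu$ is smooth and even in $\sigma$, and it solves Darboux's equation $\mu_{\sigma\sigma}+\sigma^{-1}\mu_\sigma=\Delta_y\mu$. For $\sigma>0$ it satisfies
\begin{equation}\label{mu}
|\mu|+|\nabla_y\mu|+|\mu_\sigma|\le\frac C{1+\sigma}\,\one_{||y|-\sigma|\le1},\qquad|\mu_\sigma|\le C\sigma .
\end{equation}
If we set $\sigma=(t^2-z^2)^{1/2}$, then $\mu$ becomes a smooth solution of $\Box\mu=0$ in $t\ge|z|$, equal to $G$ on $t=z$.

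Choose a smooth $\kappa:\R\to[0,1]$ that vanishes on $(-\infty,1/4]$ and equals $1$ on $[1/2,\infty)$. Choose $\zeta\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. Define
$$
U=\one_{t>z}\Big(\kappa(t)\,\kappa(z/t)\,\mu+\zeta(t)\big(g_0-\kappa(z)G\big)\Big).
$$
The first summand is extended by zero where its cutoffs vanish, and the second has compact support. The jump of $U$ across $t=z$ is $g_0$. Hence
$$
\Box U=2\partial_zg_0\,\delta(t-z)+F=-q_0\,\delta(t-z)+F,
$$
where $F$ is a function. It vanishes for $t<-2$, and for $|t|\le2$ it is bounded with bounded support.

The gradients of $z/t$ and $t^2-z^2$ are orthogonal in the Minkowski metric. So for $t>2$ we have $F=\mu\,\Box\kappa(z/t)$. This is supported where $t/4\le z\le t/2$, and there $\sigma$ is comparable to $t$. By \eqref{mu}, $\|F(t)\|_2\le Ct^{-2}$. Therefore $\|F\|_{L^1(\R;L^2)}\le C$.

\underline{STEP 2}.
We claim that, for every regular $w$, the integral
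$$
\mathcal N(w)=\iint b\cdot\big(V\,\partial_tU-P\,\nabla U\big)
$$
converges absolutely and satisfies
\begin{equation}\label{N}
|\mathcal N(w)|\le C\|b\|_2\|w\|_\E .
\end{equation}
Here $\nabla_{x,t}U$ is a measure, which we split into three parts.

The part carried by $t=z$ contributes $\int g_0\,b\cdot(V+P\theta)|_{t=z}\,dx$. This satisfies \eqref{N} by \eqref{fluxtau}.

The terms in which the derivative falls on $\kappa(t)\kappa(z/t)$, or on the second summand of $U$, are bounded pointwise by $C(1+|t|)^{-2}$. Their contribution satisfies \eqref{N} by the Cauchy--Schwarz inequality in $x$.

In the remaining terms the derivative falls on $\mu$, and
$$
V\,\partial_t\mu-P\,\nabla\mu=\frac t\sigma\Big[\mu_\sigma\Big(V+\frac zt\,P\theta\Big)-\frac\sigma t\,P\,(\nabla_y\mu,0)\Big].
$$
For fixed $x$ we have $dt=(\sigma/t)\,d\sigma$, which cancels the factor $t/\sigma$. For fixed $\sigma>0$, the flux identity \eqref{flux} with $\ell(x)=(\sigma^2+z^2)^{1/2}$ gives
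$$
\int\Big(\Big|V+\frac zt\,P\theta\Big|^2+\frac{\sigma^2}{t^2}P^2\Big)\Big|_{t=\ell(x)}dx\le\|w\|_\E^2 .
$$
By \eqref{mu} and the Cauchy--Schwarz inequality, first in $x$ and then in $\sigma$, these terms contribute at most
$$
C\|w\|_\E\int_0^\infty\big\|b\,\one_{||y|-\sigma|\le1}\big\|_2\,\frac{d\sigma}{1+\sigma}\le C\|b\|_2\|w\|_\E .
$$
This proves \eqref{N}.

\underline{STEP 3}.
Let $\eta_\varepsilon$ be a standard mollifier on $\R$, and let $U_\varepsilon$ and $F_\varepsilon$ be the convolutions of $U$ and $F$ with $\eta_\varepsilon$ in time. Then $U_\varepsilon$ vanishes for large negative $t$, and
$$
\Box U_\varepsilon=-q_0\,\eta_\varepsilon(t-z)+F_\varepsilon\in L^1(\R;L^2).
$$
So, for fixed $\varepsilon$, the energy of $U_\varepsilon$ is bounded in $t$.

Let $P,V$ correspond to $w_\beta$, and put $I(t)=\int(P\,\partial_tU_\varepsilon+V\cdot\nabla U_\varepsilon)\,dx$. By \eqref{system},
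$$
I'(t)=\int P\,\Box U_\varepsilon\,dx+\int b\cdot\big(V\,\partial_tU_\varepsilon-P\,\nabla U_\varepsilon\big)\,dx .
$$
The same identity holds, with $b=0$, for $P^0=\partial_tw^0_\beta$ and $V^0=\nabla w^0_\beta$. As $t\to+\infty$, the difference $(P-P^0,V-V^0)$ tends to zero in $L^2$. Subtracting the two identities and integrating in $t$, we get
$$
\iint q_0\,\eta_\varepsilon(t-z)(P-P^0)=\iint F_\varepsilon\,(P-P^0)+\iint b\cdot\big(V\,\partial_tU_\varepsilon-P\,\nabla U_\varepsilon\big).
$$
The first term on the right is at most $C\|\beta\|$ in absolute value. The second is an average of $\mathcal N$ over time translates of $w_\beta$, so it is bounded by $C\|b\|_2\|\beta\|$.

Finally, $P(x,z+\tau)=T_h(-ike^{-ik\tau}\beta)(x)$ is continuous in $\tau$ with values in $\Hd$, and the same is true of $P^0$. Hence the left hand side tends to $\Lambda(\beta)$ as $\varepsilon\to0$.
\end{proof}

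\emph{Proof of Proposition \ref{propR}.}
The function $g$ is unique because $\partial_z$ is injective on $L^6$.

\underline{STEP 1}.
Suppose first that $q_0=0$. If $\beta\in\D_1$, then \eqref{null} at $\tau=0$ reads
\begin{equation}\label{gen}
L_hT_h\beta=-2\partial_zT_h(-ik\beta).
\end{equation}
So for $a\in\D_1$ we may take $g=T_h(-ika)$, and $\|D_hg\|_2=\|ka\|$.

Conversely, let $a\in\D$ and $L_hT_ha=-2\partial_zg$ with $g\in\Hd$. For $\beta\in\D_c$, \eqref{skew} and \eqref{gen} give
$$
(a,-ik\beta)=-2\langle\partial_zg,T_h(-ik\beta)\rangle=-\langle L_hT_h\beta,g\rangle=-(T_h^{-1}g,\beta).
$$
Hence $-ika=T_h^{-1}g\in\D$, that is, $a\in\D_1$.

\underline{STEP 2}.
For general $q_0$, it is enough to find $g_1\in\Hd$ such that
\begin{equation}\label{g1}
L_hT_hBq_0=q_0-2\partial_zg_1,\qquad\|D_hg_1\|_2\le C_1[q_0](1+\|b\|_2).
\end{equation}
The proposition then follows from Step 1, applied to $a-Bq_0$ and $g-g_1$.

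By Lemma \ref{lemN}, Proposition \ref{propT}(i) and the Riesz representation theorem, there is $g_1\in\Hd$ that satisfies the bound in \eqref{g1} and
$$
\Lambda(\beta)=\langle L_hT_h\beta,g_1\rangle,\qquad\beta\in\D_1 .
$$
Given $\psi\in C_c^\infty(\R^3)$, define $\beta\in\D$ by $L_hT_h\beta=-2\partial_z\psi$. By Step 1, $\beta\in\D_1$ and $T_h(-ik\beta)=\psi$. The formula for free waves shows that $\int q_0\,T_0\alpha\,dx=(Bq_0,\alpha)$ for all $\alpha\in\D$. Therefore
$$
\langle q_0-L_hT_hBq_0,\psi\rangle=\int q_0\,T_h(-ik\beta)\,dx-(Bq_0,-ik\beta)=\Lambda(\beta)=-2\int g_1\,\partial_z\psi\,dx .
$$
This is the equation in \eqref{g1}.
\hfill$\Box$

\section{Applications}

We give three consequences of Theorem \ref{thB}.

\subsection{Prescribed scattering patterns}

\begin{corollary}
If $a\in\D$ vanishes for $k>K$, then $a$ is the amplitude of a potential $q_h$ with $\|q_h\|_2\le2K\|a\|$. Moreover, the amplitudes \eqref{amp} of real potentials in $C_c^\infty(\R^3)$ with $-\Delta+q\ge0$ are dense in $\D$.
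\end{corollary}

\begin{proof}
The first assertion is Theorem \ref{thB} with $q_0=0$. It shows that $\Sc(X)$ is dense in $\D$. Since $\Sc$ is continuous, $\Sc(C_c^\infty)$ is dense as well.
\end{proof}

In particular, any measurement on a bounded band of wave numbers is fitted exactly by a potential, whatever square integrable noise it contains.

\subsection{Removal of bound states}

On the line, bound states can be removed without changing the reflection coefficient (see \cite{DT}). The same is true for the fixed angle amplitude in $\R^3$.

\begin{corollary}
Let $q\in C_c^\infty(\R^3)$ be real and have no zero resonance. It may have any number of negative eigenvalues. Then $u_\infty\in Bq+\D_1$. Consequently there is $h\in X$ such that the potential $q_h$, for which $-\Delta+q_h\ge0$, has the same amplitude as $q$.
\end{corollary}

\begin{proof}
Since there is no zero resonance, \eqref{LS} is uniquely solvable also for $k=0$. Hence $u_\infty$ is bounded for $k\le1$. For $k\ge1$, put $u_s=u(\cdot,\theta,k)-e^{ikz}$, so that $u_\infty-Bq=\widehat{qu_s}(k\omega)$. The standard resolvent estimate \cite{Ag} gives $\|qu_s\|_2\le C/k$. The trace theorem on the sphere of radius $k$ then gives
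$$
\|(u_\infty-Bq)(\cdot,k)\|_{L^2(S^2)}\le Ck^{-1}\|qu_s\|_2\le Ck^{-2}.
$$
Thus $u_\infty-Bq\in\D_1$, and Theorem \ref{thB} applies with $q_0=q$.
\end{proof}

\subsection{Approximation of the potential}

Let $a\in Bq_0+\D_1$, and let $R$ be strictly larger than the bound in \eqref{apriori}. Let $a_n$ be perturbed data with $\|a_n-a\|\to0$. Let $X_n\subset C_c^\infty(\R^3)$ be increasing finite dimensional spaces whose union is dense in $X$. We choose $h_n$ to minimize
$$
\|\Sc(h)-a_n\|\qquad\text{over }\ \{h\in X_n:\|h\|_X\le R\}.
$$
This involves only the classical amplitudes \eqref{amp} of smooth compactly supported potentials.

\begin{corollary}
We have $\Sc(h_n)\to a$. Every subsequence of $(h_n)$ has a further subsequence that converges, in $\Hd$ and uniformly, to a solution $h\in X$ of $\Sc(h)=a$. Along it, $q_{h_n}\to q_h$ weakly in $L^2$ and strongly in $H^{-s}$ for every $s>0$.
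\end{corollary}

\begin{proof}
By Theorem \ref{thB} there is an exact solution with norm less than $R$. Approximating it by elements of $X_n$ and using the continuity of $\Sc$, we get $\Sc(h_n)\to a$.

Pass to a subsequence with $h_n\to h$ weakly in $X$. By \eqref{misfit} and Proposition \ref{propT}(ii), $\nabla h_n\to-D_hT_ha$ in $L^2$. Hence $h_n\to h$ in $\Hd$, and \eqref{misfit} gives $\Sc(h)=a$. By \eqref{GN}, $h_n\to h$ uniformly and $|\nabla h_n|^2\to|\nabla h|^2$ in $L^2$. Finally, $\Delta h_n$ is bounded in $L^2$ and converges to $\Delta h$ in $H^{-1}$, which gives the last assertion.
\end{proof}

This scheme uses one incident direction and data of any size. In contrast with the iteration of \cite{BCLV}, each step is a global minimization, and we obtain no rate of convergence.

\end{document}
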